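\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pd}{\partial}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Global attraction to solitary waves for generic 1D NLS with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study solutions of arbitrary size to
$$iu_t+u_{xx}=Vu+\gamma(|u|^2)|u|^{2\sigma}u\quad\text{for $(t,x)\in\R\times\R$,}$$
where $\sigma\ge1$ is an integer. For a Baire generic Schwartz potential $V$ and a generic smooth defocusing coefficient $\gamma$, every $H^1$ solution converges, uniformly on $\R$, to the set of solitary waves. If $\sigma\ge3$, it splits into one solitary wave and a free wave, up to an error which tends to zero in $\dot H^1\cap L^\infty$. Neither a spectral hypothesis on $V$ nor a Fermi golden rule is assumed.

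Morawetz estimates on double cones show that limits of time translates of a solution are localized. A counting argument then shows that a generic equation, of either sign, has no localized solutions other than solitary waves.
\end{abstract}

\section{Introduction}
This paper concerns the large time behavior of solutions to
\begin{equation}\label{eq:NLS}
\left\{\begin{aligned}
&iu_t+u_{xx}=V(x)u+f(u)\quad\text{for $(t,x)\in\R\times\R$,}\\
&u(0,\cdot)=u_0\in H^1(\R),
\end{aligned}\right.
\end{equation}
where $V$ is real, $f(u)=g(|u|^2)u$ and $g(\rho)=\rho^\sigma\gamma(\rho)$. Constant $\gamma$ gives the pure power $p=2\sigma+1$. With $G(\rho)=\int_0^\rho g$, the flow conserves
$$H(u)=\int_\R\left(|u_x|^2+V|u|^2+G(|u|^2)\right)dx,\qquad N(u)=\int_\R|u|^2dx.$$
A solitary wave is a solution $e^{i\omega t}\phi(x)$ with $\phi\in H^1$ and $\omega\in\R$. One expects that, for a generic equation, these are all that remains of a solution once its radiation has left. This is the soliton resolution conjecture (see Soffer \cite{So}), or the global attractor conjecture of Komech \cite{Ko} for the group $U(1)$.

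Small solutions have been studied since Soffer and Weinstein \cite{SW1}. In the energy class, and when $-\Delta+V$ has one eigenvalue and no zero resonance, Gustafson, Nakanishi and Tsai \cite{GNT} proved in three dimensions that they split into a solitary wave and a free wave. Mizumachi \cite{Mi} proved this on the line for $p\ge5$ by means of global local smoothing estimates. Cuccagna and Maeda \cite{CM2} obtained local convergence for every $p>1$. With several eigenvalues the linear flow has quasi-periodic solutions, and the nonlinearity must destroy them. The known results assume for this purpose a Fermi golden rule; see \cite{Si,SW2,TY}, and \cite{CM1} for the line.

Much less is known for large solutions. Tao \cite{Ta} constructed a compact attractor for radial solutions of the defocusing equation in dimensions $d\ge11$. On the line, Soffer and Stewart \cite{SS} decomposed solutions of the defocusing equation with a high power into a free wave and a weakly localized part. These works do not identify the non-radiating part. Attraction to the set of solitary waves is known for some models whose nonlinearity acts at finitely many points or through a mean field; see \cite{KK} and the survey \cite{CKK}.

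We prove the attraction for \eqref{eq:NLS} with generic $(V,g)$ in the defocusing case. The nonlinearity is local and independent of $x$, and it may be cubic near $u=0$. As in \cite{MM,KK,Ta}, we take limits of time translates and classify them. Their localization follows from Morawetz estimates with time dependent weights, in the manner of Nakanishi \cite{Na}, which we place on a double cone with its vertex at a late time.

For the classification we add to $g$ a narrow spike at a level $\rho=r$, and to $V$ many narrow bumps, all small in $C^k$. When $|u|^2$ crosses the level $r$ at one of the bumps, a pulse of high frequency is emitted. For a single equation this pulse might be cancelled by stronger radiation emitted elsewhere. However, localized solutions are so smooth in $t$ that there are more choices of bumps than distinguishable solutions. For two choices with almost the same solution the stronger radiation drops out of the difference, while the pulse remains. This contradicts localization. The counting is inspired by Mandache's argument \cite{Ma} for the inverse potential problem.

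We close with some notation. We write $\la x\ra=\sqrt{1+x^2}$, $\la u,v\ra=\int u\bar v\,dx$ and $\|\cdot\|_q$ for the $L^q$ norm. For a solution $u$ we put $\rho=|u|^2$ and $j=\operatorname{Im}(\bar uu_x)$. The relation $|x|\sim R$ means $R/4\le|x|\le4R$, and $1_A$ is the characteristic function of $A$. A set is residual if it contains a countable intersection of open dense sets.

\section{The main results and preliminaries}
Fix an integer $\sigma\ge1$. Let $X$ be the separable Fr\'echet space of real pairs $(V,\gamma)$ such that $V\in\mathcal S(\R)$ and $\gamma$ is the sum of a constant and a Schwartz function on $[0,\infty)$. We call the equation defocusing if
\begin{itemize}
\item[(D)] $\inf_{\rho>0}\rho^{1-\sigma}g'(\rho)>0$.
\end{itemize}
This defines an open set $X_+\subset X$ which contains $(V,1)$ for every $V$. Under (D) we have $g,G>0$ on $(0,\infty)$ and
$$P(\rho):=\rho g(\rho)-G(\rho)\gtrsim\rho^{\sigma+1},$$
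and all solutions are global and bounded in $H^1$ (see \cite{Ca}). Let $\cW$ be the set of all $\phi\in H^1$, including $0$, which satisfy
\begin{equation}\label{eq:B}
-\phi''+V\phi+f(\phi)+\omega\phi=0\quad\text{for some $\omega\in\R$.}
\end{equation}

\begin{thm}\label{thm1}
There is a residual subset of $X_+$ such that, for $(V,\gamma)$ in this subset and every $u_0\in H^1(\R)$, the solution of \eqref{eq:NLS} has the following properties.
\begin{itemize}
\item[(a)] $\lim_{t\to\infty}\inf_{\phi\in\cW}\|u(t)-\phi\|_{L^\infty(\R)}=0$.
\item[(b)] If $\sigma\ge3$, there are $\phi_+\in\cW$, $u_+\in H^1(\R)$ and a real function $\theta(t)$ such that
$$\lim_{t\to\infty}\Bigl(\bigl\|u(t)-e^{i\theta(t)}\phi_+\bigr\|_{\infty}
+\bigl\|\pd_x\bigl(u(t)-e^{i\theta(t)}\phi_+-e^{it\pd_x^2}u_+\bigr)\bigr\|_{2}\Bigr)=0.$$
\end{itemize}
\end{thm}

\begin{rem}
If $\phi\in\cW\setminus\{0\}$, then $V+g(|\phi|^2)\in L^1$, so $\omega\ge0$ and $\phi$ is real up to a phase. The quadratic form of $-\pd_x^2+V$ is negative on the restriction of $\phi$ to each nodal interval. Hence, if this operator has exactly one negative eigenvalue as in \cite{Mi}, Theorem \ref{thm1} says that the ground states, together with $0$, attract all solutions.
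\end{rem}

\begin{rem}
We do not prove that a prescribed nonlinearity, such as the exact pure power, is generic in this sense. For $\sigma=1,2$ we do not prove that a single solitary wave is selected. In (b) we do not prove that the error vanishes in $L^2$: some mass might escape with vanishing speed.
\end{rem}

Theorem \ref{thm1} rests on a Liouville theorem in which (D) is not needed. Put $\kappa=4/5$ if $\sigma=1$ and $\kappa=2/5$ if $\sigma\ge2$. For $m\in\mathbb N$, let $\cK_m(V,\gamma)$ be the set of solutions $U\in C(\R;H^1)$ such that, for all $t,x\in\R$ and $R\ge1$,
\begin{equation}\label{eq:K}
\|U(t)\|_{H^1}\le m,\qquad|U(t,x)|\le m\la x\ra^{-\kappa},\qquad
\int_{t-R}^{t+R}\int_{R\le|y|\le2R}|U_x(s,y)|^2\,dy\,ds\le m.
\end{equation}

\begin{thm}\label{thm2}
For $(V,\gamma)$ in a residual subset of $X$, every element of $\bigcup_m\cK_m(V,\gamma)$ is a solitary wave. In particular, so is every solution with $\sup_{t\in\R}\|\la x\ra U(t)\|_{H^1}<\infty$.
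\end{thm}

We use the following standard facts. Solutions bounded in $H^1$ are uniformly H\"older continuous in $(t,x)$, so a sequence of them has a subsequence converging locally uniformly. The limit solves the limiting equation, and it lies in $C(\R;H^1)$ by uniqueness in $L^\infty_tH^1_x$. Moreover
\begin{equation}\label{eq:cons}
\rho_t+2j_x=0,\qquad j_t+\pd_x\bigl(2|u_x|^2-\tfrac12\rho_{xx}+P(\rho)\bigr)=-V'\rho,
\end{equation}
and the integrated identities below are justified by approximation with $H^2$ data. The first identity gives
\begin{equation}\label{eq:fs}
\int_{|x|\ge2R}\rho(t)\,dx\le\int_{|x|\ge R}\rho(t_0)\,dx+C|t-t_0|/R.
\end{equation}

The next two lemmas hold for every defocusing equation.

\begin{lmm}\label{lem:loc}
Assume (D) and let $u$ be a solution of \eqref{eq:NLS}.
\begin{itemize}
\item[(a)] $\sup\{|u(t,x)|:t\ge0,\ |x|\ge R\}\to0$ as $R\to\infty$.
\item[(b)] There is an $m$ such that, whenever $t_n\to\infty$ and $u(t_n+t,x)\to U(t,x)$ locally uniformly, $U$ belongs to $\cK_m(V,\gamma)$.
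\end{itemize}
\end{lmm}

\begin{lmm}\label{lem:int}
Assume (D) and let $u$ be a solution. There is a $C$ such that, for $0<b\le1$ and $t_0\in\R$,
$$\int_\R\|u(t)\|^6_{L^\infty(|x|\ge9(1+b|t-t_0|))}\,dt\le C/b.$$
\end{lmm}

To single out one solitary wave we need one more generic property. Let $\Sigma$ be the set of solutions $(\phi,\omega)$ of \eqref{eq:B} in $(H^2(\R;\R)\setminus\{0\})\times(0,\infty)$.

\begin{lmm}\label{lem:arc}
For $(V,\gamma)$ in a residual subset of $X$, the set $\Sigma$ is a one-dimensional submanifold, and $H$ is not constant on any arc of $\Sigma$.
\end{lmm}

Lemmas \ref{lem:loc} and \ref{lem:int} are proved in Section \ref{sec:4}. Theorem \ref{thm2} and Lemma \ref{lem:arc} are proved in Section \ref{sec:5}.

\section{Proof of Theorem \ref{thm1}}
Let $(V,\gamma)\in X_+$ belong to the residual sets of Theorem \ref{thm2} and Lemma \ref{lem:arc}.

\begin{proof}[Proof of (a)]
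By Lemma \ref{lem:loc}(a), $\{u(t)\}_{t\ge0}$ is precompact in $L^\infty(\R)$. Its set $\Omega$ of limit points as $t\to\infty$ is therefore compact and connected, and it attracts $u(t)$. By Lemma \ref{lem:loc}(b), each point of $\Omega$ is $U(0)$ for some $U\in\cK_m$. Theorem \ref{thm2} gives $\Omega\subset\cW$.
\end{proof}

\begin{proof}[Proof of (b)]
Put $F=Vu+f(u)$. Let $0<\delta\le1$. Let $0\le p_+\le1$ be smooth, with $p_+(\xi)=0$ for $\xi\le\delta/2$ and $p_+(\xi)=1$ for $\xi\ge\delta$, and let $p_-(\xi)=p_+(-\xi)$. For $s\ge1$ and $z\le\delta s/2$, integration by parts bounds the convolution kernel of $e^{is\pd_x^2}p_+(D)$ at $z$ by $C_\delta(s+|z|)^{-3}$. Schur's test and symmetry give
\begin{equation}\label{eq:mv}
\bigl\|1_{|x|\le\delta s/2}\,e^{is\pd_x^2}p_\pm(D)1_{\pm x>0}\bigr\|_{B(L^2)}
+\bigl\|1_{|x|\le\delta s/2}\,e^{-is\pd_x^2}p_\pm(D)1_{\mp x>0}\bigr\|_{B(L^2)}\lesssim_\delta s^{-2}.
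\end{equation}
Lemma \ref{lem:int} with $b=\delta/20$ gives, uniformly in $t_0$,
\begin{equation}\label{eq:six}
\int_\R\|u(t)\|^6_{L^\infty(|x|\ge\delta|t-t_0|/2)}\,dt\lesssim_\delta1.
\end{equation}

If $\hat\psi\in C_0^\infty(\R\setminus[-\delta,\delta])$, then $e^{it\pd_x^2}\psi=O(t^{-2})$ in $L^2(|x|\le\delta t/2)$. By \eqref{eq:six} and $2\sigma\ge6$, the function $\la F(t),e^{it\pd_x^2}\psi\ra$ is integrable on $[0,\infty)$. Such $\psi$ are dense as $\delta$ varies, so $e^{-it\pd_x^2}u(t)$ converges weakly in $H^1$ to some $u_+$. Put $w=u-e^{it\pd_x^2}u_+$.

Let $t_n\to\infty$ and $u(t_n)\to\phi$ in $L^\infty$. We claim that
\begin{equation}\label{eq:strong}
z_n:=\pd_x(w(t_n)-\phi)\to0\quad\text{in $L^2$.}
\end{equation}
We know that $z_n\rightharpoonup0$, and that the part of $z_n$ with frequencies $|\xi|\le\delta$ is $O(\delta)$ in $L^2$. So it suffices to show, for fixed $\delta$, that $\la w_x(t_n),\psi_n\ra\to0$ for each of the four sequences
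$$\psi_n=p_\pm(D)1_{\pm x>0}z_n\quad\text{(outgoing)},\qquad\psi_n=p_\pm(D)1_{\mp x>0}z_n\quad\text{(incoming)}.$$
Note that $\psi_n\rightharpoonup0$. Following Enss \cite{En}, put $\Psi_n=e^{i(t-t_n)\pd_x^2}\psi_n$ and integrate
$$\frac d{dt}\la w_x,\Psi_n\ra=-i\la F_x,\Psi_n\ra$$
over $[t_n,\infty)$ in the outgoing case and over $[0,t_n]$ in the incoming case. The boundary term at $t=\infty$ vanishes by the definition of $u_+$. The one at $t=0$ tends to zero by \eqref{eq:mv}. We have
$$|F_x|\lesssim\la x\ra^{-2}(|u|+|u_x|)+|u|^{2\sigma}|u_x|.$$
Write $s=|t-t_n|$. By \eqref{eq:mv} and the Strichartz bound $\|\Psi_n\|_{L^4_tL^\infty_x}\lesssim1$, the times with $s\ge s_0\ge1$ contribute at most
$$\frac{C_\delta}{s_0}+C\Bigl(\int_{t\ge0,\ s\ge s_0}\|u(t)\|_{L^\infty(|x|\ge\delta s/2)}^{4(2\sigma-1)/3}\,dt\Bigr)^{3/4}.$$
Since $4(2\sigma-1)/3>6$, this tends to zero as $s_0\to\infty$, uniformly in $n$, by \eqref{eq:six} and Lemma \ref{lem:loc}(a). Now fix $s_0$. The region $s\le s_0$, $|x|\ge R$ contributes $o(1)$ as $R\to\infty$, uniformly in $n$, again by Lemma \ref{lem:loc}(a). The region $s\le s_0$, $|x|\le R$ contributes $o(1)$ as $n\to\infty$, because local smoothing makes $\psi\mapsto e^{it\pd_x^2}\psi$ compact from $L^2(\R)$ to $L^2_{loc}(\R^2)$. This proves \eqref{eq:strong}.

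Since $\la w_x(t),e^{it\pd_x^2}u_+'\ra\to0$, conservation of energy and \eqref{eq:strong} yield
\begin{equation}\label{eq:level}
H(\phi)=H(u_0)-\|u_+'\|_2^2\quad\text{for every $\phi\in\Omega$.}
\end{equation}

Let $\phi\in\Omega\setminus\{0\}$. By \eqref{eq:K} and $\sigma\ge3$, we have $\la x\ra(V+g(|\phi|^2))\in L^1$. Hence $\omega>0$ and $\phi$ is real up to a phase (see \cite{DT}). If such profiles converge in $L^\infty$ to a nonzero limit, then their frequencies converge by \eqref{eq:B}. They then decay exponentially at a uniform rate, and so converge in $H^2$. Thus the quotient of $\Omega$ by phase rotations is, near each nonzero point, homeomorphic to a subset of $\Sigma$.

This quotient is a compact connected metric space. If it had more than one point, every neighborhood of each of its points would contain a connected set with more than one point. By \eqref{eq:level}, $H$ would be constant on an arc of $\Sigma$, contrary to Lemma \ref{lem:arc}. Therefore $\Omega\subset\{e^{i\theta}\phi_+:\theta\in\R\}$ for some $\phi_+\in\cW$. Choose $\theta(t)$ to minimize $\|u(t)-e^{i\theta}\phi_+\|_\infty$. Then (b) follows from \eqref{eq:strong}.
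\end{proof}

\section{Exterior estimates}\label{sec:4}
In this section we assume (D). Constants depend on the equation and on the $H^1$ bound of $u$. Estimates for $x<0$ follow from those for $x>0$ by reflection.

\subsection{Morawetz estimates}
Fix a smooth $\zeta\ge0$ supported in $[1,9]$, positive on $[2,8]$, with $\int\zeta^4=1$. Define $\Phi$ by $\Phi''=\zeta^4$ and $\Phi=0$ on $(-\infty,1]$. Then $0\le\Phi'\le1$ and $0\le y\Phi'-\Phi\le9$, and both functions are constant for $y\ge9$. For affine functions $\xi(t)\ge0$ and $\lambda(t)\ge1$, put
$$y=\frac{x-\xi}\lambda,\qquad a=\lambda\Phi(y),\qquad\nu=\xi'+\lambda'y,\qquad Q=\int(2a_xj+a_t\rho)\,dx.$$
Here $a_x=\Phi'$ and $a_t=-\lambda'(y\Phi'-\Phi)-\xi'\Phi'$, and $(a_{xx},a_{tx},a_{tt})=\lambda^{-1}\zeta^4(1,-\nu,\nu^2)$. By \eqref{eq:cons}, $Q'=\int\mathcal M\,dx$, where
$$\mathcal M=\lambda^{-1}\zeta^4\bigl(|2u_x-i\nu u|^2+2P(\rho)\bigr)-\lambda^{-3}\Phi''''\rho-2\Phi'V'\rho.$$
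As $x\ge\lambda$ on the support of $\Phi'$, we obtain
\begin{equation}\label{eq:mor}
Q'\ge c\,\cD-C\lambda^{-3},\qquad\cD:=\int\lambda^{-1}\zeta^4\bigl(|2u_x-i\nu u|^2+\rho^{\sigma+1}\bigr)dx.
\end{equation}
If $\sigma=1$, the error $\lambda^{-3}$ can be replaced by $\lambda^{-4}$. Indeed $|\Phi''''|\lesssim\zeta^2$, so $\lambda^{-3}|\Phi''''|\rho\le c'\lambda^{-1}\zeta^4\rho^2+C\lambda^{-5}1_{1\le y\le9}$ with $c'$ as small as we like.

\begin{lmm}\label{lem:cone}
Let $t_n\to\infty$, $x_n\ge0$ and $x_n/t_n\to v<\infty$. If $u(t_n+t,x_n+x)\to U(t,x)$ locally uniformly, then
$$\int_{|t|\le R^2}\int_{4R\le x-vt\le8R}\bigl(|2U_x-ivU|^2+|U|^{2\sigma+2}\bigr)dx\,dt\le C\quad\text{for $R\ge1$,}$$
where $C$ is independent of $R$ and of the sequences.
\end{lmm}
\begin{proof}
Let $b=1/R$, and let $Q_*$ be the functional with $\xi=vt$ and $\lambda=bt$. It is bounded, so by \eqref{eq:mor} it has a limit $Q_\infty$ as $t\to\infty$. Next take
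$$\xi=x_n+v(t-t_n),\qquad\lambda=R+b|t-t_n|.$$
Call the functional $Q_n^-$ on $[t_n/2,t_n]$ and $Q_n^+$ on $[t_n,\infty)$. For large $n$ we have $\xi\ge0$ on these intervals.

For fixed $n$, the weights $a_x,a_t$ of $Q_n^+$ and of $Q_*$ differ uniformly by $o(1)$ as $t\to\infty$. Thus $Q_n^+(t)\to Q_\infty$. At $t=t_n/2$ the same comparison holds for $Q_n^-$ as $n\to\infty$, except that $\lambda'=-b$, and this increases $a_t$. Thus $Q_n^-(t_n/2)\ge Q_\infty-o(1)$. At the vertex,
\begin{equation}\label{eq:vertex}
Q_n^-(t_n)-Q_n^+(t_n)=2b\int(y\Phi'-\Phi)\rho\,dx\le18b\int_{x\ge R}\rho(t_n)\,dx.
\end{equation}
Integrate \eqref{eq:mor} over both intervals and add. The constant $Q_\infty$ cancels, and
$$\int_{t_n/2}^\infty\cD\,dt\lesssim b+\frac1{bR^2}+o(1)=\frac2R+o(1).$$
For $|t-t_n|\le R^2$ and $4R\le x-\xi\le8R$ we have $R\le\lambda\le2R$, $\zeta(y)\gtrsim1$ and $\nu=v+O(1/R)$. The lemma follows by weak lower semicontinuity.
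\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:int}]
Take $\xi=0$ and $\lambda=1+b|t-t_0|$, and let $M(t,x)=\int_{-\infty}^x\rho$. We use a variant of the interaction functionals of \cite{CGT,PV,SS}, namely the bounded quantity $Q_2=\int M(2a_xj+a_t\rho)\,dx$. From \eqref{eq:cons}, $M_t=-2j$ and $4\rho|u_x|^2-4j^2=\rho_x^2$, we find for $t\ne t_0$
$$Q_2'=\int\Bigl(M\mathcal M+2\Phi'\bigl(\rho_x^2+\rho P(\rho)\bigr)-2\lambda^{-2}\Phi'''\rho^2\Bigr)dx\ge2\int_{x\ge9\lambda}\rho_x^2\,dx-C\lambda^{-2}.$$
Hence $\int_\R\int_{x\ge9\lambda}\rho_x^2\,dx\,dt\lesssim1/b$. Finally $\rho(x)^3\le\frac94N(u)\int_x^\infty\rho_x^2$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:loc}}
\begin{proof}[Proof of (a)]
If (a) fails, we may assume that $|u(t_n,x_n)|\ge c>0$ with $t_n\ge0$ and $x_n\to\infty$. By \eqref{eq:fs} and the $H^1$ bound, $x_n=O(t_n)$. Along a subsequence, $x_n/t_n\to v$, and $u(t_n+t,x_n+x)$ converges to a solution $U\ne0$ of the equation with $V=0$. Apply Lemma \ref{lem:cone} with $x_n-6R$ in place of $x_n$, and let $R\to\infty$. This gives
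$$\int_\R\|2U_x-ivU\|_2^2\,dt<\infty.$$
So $\|2U_x-ivU\|_2\to0$ along some sequence of times, and then also $\|U\|_\infty\to0$. The quantity $\int(\frac14|2U_x-ivU|^2+G(|U|^2))dx$ is conserved when $V=0$, and it must therefore vanish. Thus $U=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of (b)]
Now $\rho=|U|^2$, and we may assume that $R$ is large. Apply Lemma \ref{lem:cone} with $x_n=0$ and the times $t_n+t_0$. After a finite covering we obtain, for every $t_0$,
\begin{equation}\label{eq:shell}
\int_{|t-t_0|\le R^2}\int_{|x|\sim R}\bigl(|U_x|^2+\rho^{\sigma+1}\bigr)dx\,dt\lesssim1.
\end{equation}
It remains to prove the pointwise bound in \eqref{eq:K}.

\emph{Step 1: an improvement for $\sigma=1$.} Put $\mathfrak m(R)=\sup_t\int_{|x|\ge R}\rho$. Suppose that $\mathfrak m(R)\lesssim R^{-\beta}$ with $0\le\beta<1$, and let $T=R^{(5-\beta)/2}$. We claim that
\begin{equation}\label{eq:impr}
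\int_{|t-t_0|\le T}\int_{|x|\sim R}\bigl(|U_x|^2+\rho^2\bigr)dx\,dt\lesssim R^{-(1+\beta)/2},\qquad\mathfrak m(R)\lesssim R^{-(1+\beta)/2}.
\end{equation}
Form $Q$ for the solution $U$ with $\xi=0$, $\lambda=R+b|t-t_0|$ and $b=R/T$. Then $Q\le2\int\Phi'j$ for $t>t_0$, and $Q\ge2\int\Phi'j$ for $t<t_0$.

Consider $\tau\le\pm(t-t_0)\le2\tau$ with $\tau\to\infty$. By \eqref{eq:shell}, the time average of $\int_{b\tau\le|x|\le\tau^2}|U_x|^2$ is $O(\tau^{-1}\log\tau)$. By \eqref{eq:fs}, the mass in $|x|\ge\tau^2$ is $o(1)$. Hence $\int\Phi'j\to0$ along suitable sequences $t\to\pm\infty$. Now \eqref{eq:mor}, with the error $\lambda^{-4}$, and the analogue of \eqref{eq:vertex} give
$$\int_\R\cD\,dt\lesssim b\,\mathfrak m(R)+b^{-1}R^{-3}\lesssim R^{-(3+\beta)/2}.$$
Since $|\nu|\lesssim b$ on the support of $\zeta$, and $b^2T\mathfrak m(R)\lesssim R^{-(1+\beta)/2}$, the first bound in \eqref{eq:impr} follows.

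By the Schwarz inequality, $\int_{|t-t_0|\le T}\int_{|x|\sim R}\rho\lesssim T/R$. Let $\chi$ be a cutoff at scale $R$, supported in $|x|\sim R$. Over $|t-t_0|\le T$, the function $\int\chi\rho\,dx$ has average $O(1/R)$. By \eqref{eq:cons}, its total variation is at most
$$CR^{-1}(T/R)^{1/2}R^{-(1+\beta)/4}=CR^{-(1+\beta)/2}.$$
Summing over dyadic scales gives the second bound in \eqref{eq:impr}. Starting from $\beta=0$, we reach $\beta=1/2$ and then $\beta=3/4$.

\emph{Step 2: the pointwise bound.} From now on put
$$(\mu,e,T)=(R^{-3/4},R^{-7/8},R^{13/8})\ \text{ if $\sigma=1$,}\qquad(\mu,e,T)=(1,1,R^2)\ \text{ if $\sigma\ge2$.}$$
By \eqref{eq:shell} and \eqref{eq:impr} with $\beta=3/4$,
$$\sup_t\int_{|x|\sim R}\rho\lesssim\mu,\qquad\int_{|t-t_0|\le T}E(t)\,dt\lesssim e,\qquad\text{where }E(t)=\int_{|x|\sim R}|U_x|^2.$$
The function $A(t)=\sup_{|x|\sim R}|U|$ satisfies $A^4\lesssim\mu E+\mu^2R^{-2}$. In both cases it follows that $\int_{|t-t_0|\le T}A^{2\sigma}dt\lesssim1$.

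Let $z=U(t,x+h)-U(t,x)$ with $0<h\le R/4$. Let $\chi$ be a cutoff at scale $R$, equal to $1$ on $[R,9R/4]$ and supported in $[R/2,3R]$. On the support of $\chi$ we have $\|z\|_2^2\lesssim h^2E$ and $\|z_x\|_2^2\lesssim E$. The equation therefore gives
$$\Bigl|\frac d{dt}\|\chi z\|_2^2\Bigr|\lesssim\frac hRE+A^{2\sigma}\|\chi z\|_2^2+hR^{-9},$$
where the last term comes from $V(x+h)-V(x)$. Apply Gronwall's inequality, starting at a time $t_1$ with $|t_1-t_0|\le T$ and $E(t_1)\lesssim e/T$. We get
$$\|\chi z(t_0)\|_2^2\lesssim\min(h^2e/T,\mu)+he/R.$$
For $x_0\in[R,2R]$, let $U_h$ be the mean of $U(t_0,\cdot)$ over $[x_0,x_0+h]$. Then
$$|U_{2h}-U_h|\le h^{-1/2}\|\chi z(t_0)\|_2,\qquad|U(t_0,x_0)-U_h|\lesssim h^{1/2},\qquad|U_h|\lesssim(\mu/h)^{1/2}.$$
Summing over dyadic $h$ between $R^{-2}$ and $R/4$, we obtain
$$|U(t_0,x_0)|\lesssim R^{-1}+(\mu/R)^{1/2}+(e/R)^{1/2}\log R+(\mu e/T)^{1/4}.$$
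This is $O(R^{-13/16})$ if $\sigma=1$ and $O(R^{-1/2}\log R)$ if $\sigma\ge2$. In both cases it is $O(R^{-\kappa})$.
\end{proof}

\section{Generic properties}\label{sec:5}
In this section (D) is not assumed.

\subsection{High energy estimate}
Let $\Pi_\lambda$, $\lambda=1,2,4,\dots$, be Littlewood--Paley projections in the variable $t$, and let $\Pi_{\le\mu}=\sum_{\lambda\le\mu}\Pi_\lambda$. For $s>0$ put $\|w\|_{C^s}=\sup_\lambda\lambda^s\|\Pi_\lambda w\|_{L^\infty_t}$. We use Moser's estimate (see \cite[Chapter 2]{BCD}): if $\mathcal F$ is smooth, $\mathcal F(0)=0$ and $\|w\|_\infty\le1$, then $\|\mathcal F(w)\|_{C^s}\lesssim\|w\|_{C^s}$, with a constant involving finitely many derivatives of $\mathcal F$. Applied to $w/\|w\|_\infty$, it gives
\begin{equation}\label{eq:moser}
\|f(w)\|_{C^s}\lesssim\|w\|_\infty^{2\sigma}\|w\|_{C^s}\quad\text{for $\|w\|_\infty\lesssim m$.}
\end{equation}

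\begin{lmm}\label{lem:reg}
Let $U\in\cK_m(V,\gamma)$ and $s>0$.
\begin{itemize}
\item[(a)] $\sup_x\|U(\cdot,x)\|_{C^s}\le C$, where $C$ depends only on $s$, $m$, $\|\la x\ra^2V\|_\infty$ and bounds for finitely many derivatives of $\gamma$.
\item[(b)] Suppose that $g=\rho^\sigma\gamma_0+h$, where $|h|\le\beta\le1$ and $h=0$ on $[0,r/2]$. Let $L>0$ satisfy $m^2\la L\ra^{-2\kappa}<r/2$. Then
$$\|\Pi_\lambda U(\cdot,x)\|_\infty\le
\begin{cases}C(\lambda^{-s}+\beta\lambda^{-1/4})&\text{for all $x$,}\\ C\lambda^{-s}&\text{for $|x|\ge L+1$,}\end{cases}$$
where $C$ depends only on $s$, $m$, $L$, $\gamma_0$ and $\|\la x\ra^2V\|_\infty$.
\end{itemize}
\end{lmm}
\begin{proof}
Let $F=VU+f(U)$. We first show that, for $\lambda\ge2$ and $x\ge0$,
\begin{equation}\label{eq:side}
\|\Pi_\lambda U(\cdot,x)\|_\infty\lesssim\lambda^{-1/4}\int_\R\Bigl(\la y\ra^{1/2}1_{y\ge x}+e^{-c\sqrt\lambda|x-y|}\Bigr)\|\Pi_\lambda F(\cdot,y)\|_\infty\,dy.
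\end{equation}
The mirror image holds for $x\le0$. Split $\Pi_\lambda=\Pi^++\Pi^-$ according to the sign of $i\pd_t$.

The function $\Pi^-U$ is the unique bounded solution of $(\pd_x^2+i\pd_t)w=\Pi^-F$ with negative frequencies. With $k=\sqrt{-i\pd_t}$, it is therefore $-\int(2k)^{-1}e^{-k|x-y|}\Pi^-F(y)\,dy$. This is bounded by the second term in \eqref{eq:side}.

For $w=\Pi^+U$ put $k=\sqrt{i\pd_t}$. Variation of constants gives, for $y>x$,
$$w(x)=\cos(k(y-x))w(y)-\frac{\sin(k(y-x))}kw_x(y)+\int_x^y\frac{\sin(k(z-x))}k\Pi^+F(z)\,dz.$$
Let $K(t,z)$ be the convolution kernel of $k^{-1}\sin(kz)$, smoothly cut off to the frequencies $i\pd_t\approx\lambda$. Plancherel's theorem and the inequality $\|K\|_1^2\lesssim\|K\|_2\|tK\|_2$ give
\begin{equation}\label{eq:ker}
\|K(\cdot,z)\|_2\lesssim1,\qquad\|K(\cdot,z)\|_1\lesssim\lambda^{-1/2}(1+\sqrt\lambda|z|)^{1/2}.
\end{equation}
Integration by parts gives $|K(t,z)|\lesssim_\lambda t^{-2}$ for $|t|\ge C\la z\ra$.

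Average the formula in $y$ against $\chi_R=R^{-1}\chi(y/R)$, where $\chi\in C_0^\infty(1,2)$, $\chi\ge0$ and $\int\chi=1$. After an integration by parts, the first two terms become
$$-\int\frac{\sin(k(y-x))}k\bigl(2\chi_R(y)w_x(y)+\chi_R'(y)w(y)\bigr)dy.$$
For fixed $\lambda$ and $x$ this is $O(R^{-1/2})$. For the term with $\chi_R'$, use the $L^1$ bound on $K$. For the other term, use the $L^2$ bound and the last inequality of \eqref{eq:K} when the time lag is $O(R)$, and use the pointwise bound on $K$ and the $H^1$ bound otherwise. Letting $R\to\infty$ and using \eqref{eq:ker}, we obtain \eqref{eq:side}.

By \eqref{eq:K}, $|V|+|U|^{2\sigma}\lesssim\la y\ra^{-8/5}$, and $\la y\ra^{1/2-8/5}$ is integrable. So \eqref{eq:side} gives $\|\Pi_\lambda U\|_\infty\lesssim\lambda^{-1/4}$. By \eqref{eq:moser}, it improves $s$ to $s+1/4$ in (a). This proves (a).

Let $f_0$ be the nonlinearity with coefficient $\gamma_0$, and suppose that the first bound in (b) holds for some $s$. Put $U_1=\Pi_{\le\beta^{-1/s}}U$. Then $\|U_1\|_{C^s}\lesssim1$, $|U-U_1|\lesssim\beta$ and $|U_1|\lesssim\la y\ra^{-\kappa}$. The term $h(|U|^2)U$ is $O(\beta)$ and vanishes for $|y|\ge L$. Hence
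$$F=VU_1+f_0(U_1)+O(\beta\la y\ra^{-8/5}),\qquad\|\Pi_\lambda F(\cdot,y)\|_\infty\lesssim\la y\ra^{-8/5}(\lambda^{-s}+\beta).$$
Now \eqref{eq:side} gives the first bound for $s+1/4$. Finally, if the second bound holds for $|x|\ge L'\ge L$, then \eqref{eq:side} and \eqref{eq:moser} for $f_0$ give it with $s+1/4$ for $|x|\ge L''$, for any $L''>L'$. This proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
For $m\in\mathbb N$ and rational numbers $x_*$ and $r>0$, let $Y(m,x_*,r)$ be the set of $(V,\gamma)\in X$ for which some $U\in\cK_m(V,\gamma)$ satisfies
\begin{equation}\label{eq:cross}
\rho(0,x_*)=r,\qquad|\rho_t(0,x_*)|\ge1/m,\qquad\text{where }\rho=|U|^2.
\end{equation}
The conditions \eqref{eq:K} pass to locally uniform limits. By Lemma \ref{lem:reg}(a), so does \eqref{eq:cross}. Hence $Y(m,x_*,r)$ is closed.

Suppose that $(V,\gamma)$ lies in none of these sets, and let $U\in\cK_m$, $U\ne0$. A nonconstant $C^1$ function has nonzero derivative at some point where its value is rational. As the classes $\cK_m$ increase with $m$ and are invariant under time translation, $\rho$ must be independent of $t$. Then $j=0$ by \eqref{eq:cons}. On an interval where $\rho>0$ we thus have $U=\sqrt{\rho(x)}e^{i\theta(t)}$, and the equation shows that $\theta'$ is a constant $\omega$.

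For fixed $s$, the function $Z=U(t+s,x)-e^{i\omega s}U(t,x)$ vanishes on this interval and solves $Z_{xx}=(V+g(\rho)-i\pd_t)Z$. The same is true of $\Pi_{\le\lambda}Z$. For that function the equation is a linear ordinary differential equation in $x$, in a Banach space of band-limited functions on which $\pd_t$ is bounded. So $Z=0$ everywhere, and $U$ is a solitary wave.

It remains to show that $Y=Y(m,x_*,r)$ has no interior point. Suppose that $(V_0,\gamma_0)$ is one. Then there is an integer $k$ such that all perturbations of $(V_0,\gamma_0)$ with support in a fixed compact set and small $C^k$ norm belong to $Y$. We take $k$ so large that the bound of Lemma \ref{lem:reg}(a) with $s=3$ is uniform for these perturbations. Fix $L\ge|x_*|+1$ as in Lemma \ref{lem:reg}(b), and let $f_0$ be the nonlinearity with coefficient $\gamma_0$.

\medskip\noindent\emph{Step 1: the perturbations.} For a large parameter $\Lambda$ put
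\begin{gather*}
\ell=\Lambda^{-2},\qquad\alpha=\ell^{k+3},\qquad\beta=\alpha\ell\Lambda^{-2},\qquad\eps=\alpha\beta\ell,\\
d=\Lambda^{-1/4},\qquad\mu=\Lambda^{1/100},\qquad J=\lfloor\mu^4\rfloor\le\Lambda^{1/25}.
\end{gather*}
All constants below are independent of $\Lambda$. The number $\eps$ will be the size of the pulse.

Let $\Gamma=\Gamma_0*\Gamma_0$, where $\Gamma_0\in C_0^\infty(-\frac12,\frac12)$ is real, even and nonzero, and $|\Gamma|\le1$. The Fourier transform of $\Gamma$ is nonnegative and has isolated zeros. Let $\psi\in C_0^\infty(-1,1)$ be real with $\int\psi=1$. For $1\le i\le J$ put
$$x_i=x_*+(i-\tfrac12)d/J,\qquad\psi_i(x)=\psi((x-x_i)/\ell).$$
Let $I=[x_*,x_*+d]$ and $\cB=\bigcup_i[x_i-\ell,x_i+\ell]\subset I$. For $\theta\in\{0,1\}^J$ define
$$q=1+\alpha\sum_i\theta_i\psi_i,\qquad V_\theta=V_0+q''/q,\qquad g=\rho^\sigma\gamma_0+h,\qquad h(\rho)=\beta\Gamma(\Lambda(\rho-r)).$$
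The perturbations have $C^k$ norms $O(\ell)$ and $O(\beta\Lambda^k)$, which tend to zero. So for each $\theta$ there is a solution $U=U_\theta\in\cK_m$ of the perturbed equation which satisfies \eqref{eq:cross}.

By Lemma \ref{lem:reg}(a) and the equation, $U_t$, $U_{tt}$, $U_{xx}$ and $U_{txx}$ are uniformly bounded, and hence so are $U_x$ and $U_{tx}$. There is therefore a $c_0\in(0,1)$ such that
\begin{equation}\label{eq:trans}
1/(2m)\le|\rho_t|\le C\quad\text{for $|t|\le c_0$ and $x\in I$.}
\end{equation}

Put $v=U/q$. Then $(q^2v_x)_x+iq^2v_t=q^2(V_0+g(\rho))v$, that is,
\begin{equation}\label{eq:v}
v_{xx}+iv_t=V_0v+f_0(v)+T+R_1+\pd_xR_2,
\end{equation}
where $T=q^2h(\rho)v$ and
$$R_1=(q^2-1)(V_0v-iv_t)+qf_0(qv)-f_0(v),\qquad R_2=-(q^2-1)v_x.$$
Note that $|R_1|+|R_2|\lesssim\alpha1_\cB$.

Call a function \emph{almost smooth} if, for every $s$, it is the sum of a function uniformly bounded in $C^s$ and a function which is $O(\beta)$. By Lemma \ref{lem:reg}(b) and its proof, $U$ and $v$ are almost smooth. By Moser's estimate, so are smooth functions of almost smooth functions. Write $w^\flat=\Pi_{\le\mu}w$. An almost smooth $w$ satisfies $w=w^\flat+O(\beta)$, because $\mu^{-s}\le\beta$ for large $s$.

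For $\lambda$ comparable to $\Lambda$, Lemma \ref{lem:reg}(b) gives $|\Pi_\lambda U|\lesssim\beta\Lambda^{-1/4}$. The equation then gives $|\Pi_\lambda U_{xx}|\lesssim\beta\Lambda^{3/4}$, and interpolation gives $|\Pi_\lambda U_x|\lesssim\beta\Lambda^{1/4}$. Also $\alpha^{-1}(qf_0(qv)-f_0(v))$ is almost smooth. Consequently, for fixed $\chi\in C_0^\infty(\R)$ and $\eta\in C_0^\infty(\R\setminus\{0\})$,
\begin{equation}\label{eq:R}
\|\eta(i\pd_t/\Lambda)(\chi R_1)\|_{L^2_t\cap L^\infty_t}+\Lambda^{1/2}\|\eta(i\pd_t/\Lambda)(\chi R_2)\|_{L^2_t\cap L^\infty_t}\lesssim\alpha\beta\Lambda^{3/4}1_\cB(x).
\end{equation}
Here we used that multiplication by $\chi(t)$ moves frequencies by $o(\Lambda)$, up to an error $O(\Lambda^{-\infty})$, that is, smaller than any power of $1/\Lambda$.

\medskip\noindent\emph{Step 2: two solutions which almost coincide.} Divide $[-L-2,L+2]$ into $O(\mu)$ intervals of length at most $1/\mu$, one of which is $I$. At each endpoint, record $v^\flat$ with precision $\beta$ at $\lceil\mu^2\rceil$ equally spaced times covering $[-1,1]$. There are at most $\exp(C\mu^3\log\Lambda)<2^J$ possible records. So two different choices $\theta$ and $\tilde\theta$ give the same record. We mark the objects belonging to $\tilde\theta$ with a tilde and put $D=v-\tilde v$. We claim that
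\begin{equation}\label{eq:D}
|D|\lesssim\beta+\alpha\ell J1_I(x)\quad\text{for $|t|\le1$ and $|x|\le L+2$.}
\end{equation}

Fix $n$ with $\mu^{-n}\le\beta$; it can be chosen independently of $\Lambda$. Bernstein's inequality gives $|\pd_t^nD^\flat|\lesssim\mu^n$. By Lagrange interpolation at $n$ neighboring times, $D^\flat=O(\beta)$ at all the endpoints for $|t|\le1$. Applying $\Pi_{\le\mu}$ to \eqref{eq:v}, and using $f_0(v)^\flat=f_0(v^\flat)+O(\beta)$, we get
$$D^\flat_{xx}=-iD^\flat_t+O\bigl(|D^\flat|+\beta+\alpha1_\cB\bigr)+\pd_xO(\alpha1_\cB).$$
Let $I'$ be one of the intervals, and let $Z$ be the supremum of $|D^\flat|$ on $[-1,1]\times I'$. Interpolation of derivatives on $[-1,1]$ gives $|D^\flat|+|D_t^\flat|\lesssim\mu Z^{1-1/n}$ there. The Dirichlet Green function of $\pd_x^2$ on $I'$ is $O(1/\mu)$ and has bounded derivative. Therefore
$$Z\lesssim\beta+\mu^{-1}Z^{1-1/n}+\alpha|\cB\cap I'|.$$
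This implies $Z\lesssim\beta+\mu^{-n}+\alpha|\cB\cap I'|$, and \eqref{eq:D} follows.

In particular, since $|h'|\lesssim\beta\Lambda$,
\begin{equation}\label{eq:T}
|T-\tilde T|\lesssim\beta\Lambda\bigl(\alpha1_\cB+\alpha\ell J1_I+\beta\bigr)\quad\text{for $|t|\le1$.}
\end{equation}
Both $T$ and $\tilde T$ vanish for $|x|\ge L$. For each $x\in I$, by \eqref{eq:trans}, they vanish for all $|t|\le c_0$ outside a set of measure $O(1/\Lambda)$.

\medskip\noindent\emph{Step 3: the high frequency part of $D$.} Choose $\chi_n\in C_0^\infty(-c_0,c_0)$, $n\ge1$, with $\chi_1=1$ near $0$ and $\chi_{n+1}=1$ on $\supp\chi_n$. Choose real even $\eta_n\in C_0^\infty(\{\frac14<|\tau|<4\})$ with $\eta_1=1$ on $[1,2]$ and $\eta_{n+1}=1$ near $\supp\eta_n$. Let $\vartheta(x)$ be smooth, equal to $1$ for $|x|\le L+1$ and to $0$ for $|x|\ge L+2$. Put
$$M_n=\eta_n(i\pd_t/\Lambda),\qquad W_n=\chi_n\vartheta D,\qquad b_n=\sup_x\|M_nW_n\|_{L^2_t}.$$
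Write $V_0D+f_0(v)-f_0(\tilde v)=A_1D+A_2\bar D$, where $A_1,A_2$ are the almost smooth coefficients given by the integral form of the mean value theorem. Then
\begin{equation}\label{eq:W}
(\pd_x^2+i\pd_t)W_n=\chi_n(T-\tilde T)+\chi_n\bigl(R_1-\tilde R_1+\pd_x(R_2-\tilde R_2)\bigr)+E_n,
\end{equation}
where
$$E_n=\chi_n\vartheta(A_1D+A_2\bar D)+i\chi_n'\vartheta D+\chi_n(2\vartheta'D_x+\vartheta''D).$$
We have
\begin{equation}\label{eq:E}
\|M_nE_n\|_{L^1_xL^2_t}\lesssim b_{n+1}+\eps.
\end{equation}
To see this, first replace $A_1,A_2$ by $A_1^\flat,A_2^\flat$. By \eqref{eq:D} this costs $O(\beta^2+\beta\alpha\ell Jd)=O(\eps)$. Multiplication by $\chi_nA_1^\flat$, $\chi_nA_2^\flat$ or $\chi_n'$ moves frequencies by at most $\Lambda^{1/2}$, up to $O(\Lambda^{-\infty})$. In the resulting terms we may thus replace $\vartheta D$ by $M_{n+1}W_{n+1}$, which gives $O(b_{n+1})$. The last term of $E_n$ is supported in $|x|\ge L+1$. There $D$ is bounded in every $C^s$ by Lemma \ref{lem:reg}(b). By the equation and interpolation the same is true of $D_x$. So this term contributes $O(\Lambda^{-\infty})$, and \eqref{eq:E} is proved.

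By \eqref{eq:T} and the remark following it, $\|\chi_n(T-\tilde T)\|_{L^1_xL^2_t}\lesssim\eps J\Lambda^{1/2}$. Now take the Fourier transform of \eqref{eq:W} in $t$. As $W_n$ has compact support in $x$, we can invert $\pd_x^2+\tau$ with the kernel
$$1_{y>x}\frac{\sin(\sqrt\tau(y-x))}{\sqrt\tau}\quad(\tau>0),\qquad-\frac{e^{-\sqrt{|\tau|}|x-y|}}{2\sqrt{|\tau|}}\quad(\tau<0).$$
For $|\tau|$ comparable to $\Lambda$, this kernel is $O(\Lambda^{-1/2})$ and its $y$-derivative is $O(1)$. The inequalities of Minkowski and Plancherel, with \eqref{eq:R} and \eqref{eq:E}, give
$$b_n\lesssim\Lambda^{-1/2}\bigl(b_{n+1}+\eps J\Lambda^{3/4}\bigr).$$
Each $b_n$ is bounded. After a number of iterations depending only on $k$, we obtain
\begin{equation}\label{eq:b}
b_2\lesssim\eps J\Lambda^{1/4}.
\end{equation}

\medskip\noindent\emph{Step 4: the pulse from one bump.} We may assume that $\theta_i=1$ and $\tilde\theta_i=0$ for some $i$. By \eqref{eq:cross} and \eqref{eq:trans}, there is a time $t_i=O(d)$ with $\tilde\rho(t_i,x_i)=r$. Fix a nonzero $a\in C_0^\infty(1,2)$ with $a\ge0$, and consider the free wave focusing at $(t_i,x_i)$,
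$$\Psi(t,x)=\int a(\tau)\exp\Bigl(-i\Lambda\tau(t-t_i)+i\sqrt{\Lambda\tau}\,(x-x_i)\Bigr)d\tau.$$
We have $M_1\Psi=\Psi$. By van der Corput's lemma, and by the argument for \eqref{eq:ker},
\begin{gather*}
|\Psi|\lesssim(1+\sqrt\Lambda|x-x_i|)^{-1/2},\qquad\|\Psi\|_{L^2_t}\lesssim\Lambda^{-1/2},\\
\|\Psi\|_{L^1_t}+\Lambda^{-1/2}\|\Psi_x\|_{L^1_t}\lesssim\Lambda^{-7/8}\quad\text{for $x\in I$.}
\end{gather*}
Since $(\pd_x^2+i\pd_t)\Psi=0$ and $W_1$ has compact support, the right side of \eqref{eq:W} with $n=1$ is orthogonal to $\Psi$ in $L^2(\R^2)$. The contributions to this scalar product are as follows.
\begin{itemize}
\item $E_1$ gives $O(\eps J\Lambda^{-1/4})$, by \eqref{eq:E} and \eqref{eq:b}.
\item The terms with $R_1$ and $R_2$ give $O(\eps J\Lambda^{-1/8})$, by \eqref{eq:R}.
\item By \eqref{eq:T}, $T-\tilde T$ gives $O(\eps/\Lambda)$ from $x\notin I$, and $O(\eps Jd)$ from $x\in I\setminus\cB$.
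\item Each bump other than the $i$th is at distance $\gtrsim d/J$ from $x_i$. Together they give $O(\eps J(\sqrt\Lambda\,d/J)^{-1/2})=O(\eps J^{3/2}\Lambda^{-1/8})$.
\end{itemize}
All of these are $o(\eps)$, because $J\le\Lambda^{1/25}$. Therefore
\begin{equation}\label{eq:zero}
\int_\R\int_{|x-x_i|\le\ell}\chi_1(T-\tilde T)\bar\Psi\,dx\,dt=o(\eps).
\end{equation}

On this bump $q=1+\alpha\psi_i$ and $\tilde q=1$. By \eqref{eq:D}, $\rho-\tilde\rho=2\alpha\psi_i\tilde\rho+O(\alpha\ell J)$. Since $\Lambda\ell J\le1$ and $\Lambda^2\alpha\le1$, Taylor's formula gives
$$T-\tilde T=2\alpha\beta\Lambda\,\psi_i\,\Gamma'(\Lambda(\tilde\rho-r))\,\tilde\rho\,\tilde v+O(\alpha\beta).$$
The error is supported on a set of measure $O(\ell/\Lambda)$, so it contributes $O(\eps/\Lambda)$ to \eqref{eq:zero}. Put $t=t_i+s/\Lambda$ and $p=\tilde\rho_t(t_i,x_i)$. On the support of the main term we have $s=O(1)$ and $\chi_1=1$, and
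$$\Lambda(\tilde\rho-r)=ps+O(1/\Lambda),\qquad\bar\Psi=\int a(\tau)e^{i\tau s}d\tau+o(1).$$
Hence the left side of \eqref{eq:zero} equals
\begin{align*}
&2\eps r\,\tilde v(t_i,x_i)\iint\Gamma'(ps)a(\tau)e^{i\tau s}\,d\tau\,ds+o(\eps)\\
&\qquad=-\frac{2i\eps r\,\tilde v(t_i,x_i)}{p|p|}\int\tau a(\tau)\Bigl(\int\Gamma(y)e^{i\tau y/p}dy\Bigr)d\tau+o(\eps).
\end{align*}
By the choice of $\Gamma$, the last integral is a positive continuous function of $p\ne0$. Moreover $1/(2m)\le|p|\le C$ and $|\tilde v(t_i,x_i)|=\sqrt r$. So the modulus of the whole expression is at least $c\eps$, which contradicts \eqref{eq:zero} for large $\Lambda$.

Thus each $Y(m,x_*,r)$ is closed and nowhere dense, and Theorem \ref{thm2} is proved.\qed

\subsection{Proof of Lemma \ref{lem:arc}}
Let $\mathcal F(\phi,\omega;V,\gamma)\in L^2$ be the left side of \eqref{eq:B}, for real $\phi\in H^2\setminus\{0\}$ and $\omega>0$. At a zero of $\mathcal F$, the derivative $\mathcal L=\pd_\phi\mathcal F$ is a self-adjoint Fredholm Schr\"odinger operator whose kernel has dimension at most one. As the zeros of $\phi$ are isolated, there is a $\chi\in C_0^\infty$ such that $\chi\phi$ and the range of $\mathcal L$ span $L^2$.

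For all nearby $(V,\gamma)$, the map $(\phi,\omega,s)\mapsto\mathcal F(\phi,\omega;V+s\chi,\gamma)$ is then a submersion for small $s$ and for $(\phi,\omega)$ near a small closed ball $B$. Its zero set is a surface. Apply Sard's theorem to the coordinate $s$ on this surface. For almost every small $s$, the derivative $\pd_{(\phi,\omega)}\mathcal F$ is onto at all zeros in $B$. The set of nearby $(V,\gamma)$ for which this fails is relatively closed, because Fredholm maps are locally proper. So it is nowhere dense. By separability, countably many such neighborhoods cover all zeros of $\mathcal F$. For $(V,\gamma)$ in a residual set, $\pd_{(\phi,\omega)}\mathcal F$ is therefore onto at every point of $\Sigma$, and $\Sigma$ is a curve.

Suppose that $H$ is constant on an arc of such a curve. Along $\Sigma$ we have $dH=-\omega\,dN$, so $N$ is constant too. A nonzero tangent vector $(\dot\phi,\dot\omega)$ satisfies
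$$\mathcal L\dot\phi+\dot\omega\phi=0,\qquad\la\phi,\dot\phi\ra=0.$$
If the kernel of $\mathcal L$ were spanned by some $e\ne0$, surjectivity would give $\la e,\phi\ra\ne0$. Then $\dot\omega=0$, and $\dot\phi$ would be a nonzero multiple of $e$, contrary to $\la\phi,\dot\phi\ra=0$. So $\mathcal L$ is invertible, and the arc is parametrized by $\omega$. It contains points $(\phi_l,\omega_l)$, $l=1,2,3$, with rational $\omega_1<\omega_2<\omega_3$ in arithmetic progression. For these points
$$\Theta:=S_1-2S_2+S_3=0,\qquad\text{where }S_l=H(\phi_l)+\omega_lN(\phi_l).$$

Fix such rational frequencies. By the implicit function theorem and separability, the triples $(\phi_1,\phi_2,\phi_3)$ of nonzero solutions with invertible $\mathcal L$ lie on countably many graphs over open subsets of $X$. On each graph $\Theta$ is a continuous function of $(V,\gamma)$. Since $\phi_l$ is a critical point of $H+\omega_lN$, the derivative of $\Theta$ in a direction $\chi\in C_0^\infty$ of the potential is
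$$\int\chi\,(\phi_1^2-2\phi_2^2+\phi_3^2)\,dx.$$
This is nonzero for some $\chi$, because $e^{\sqrt{\omega_l}\,x}\phi_l(x)$ has a finite nonzero limit as $x\to\infty$. So the zero set of $\Theta$ is nowhere dense. Removing these countably many sets proves the lemma.\qed

\end{document}
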